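\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\SO}{{\rm SO}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bx}{\mathbf x}
\newcommand{\bs}{\backslash}
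\newcommand{\e}{\varepsilon}

\title{The $(2n+4)$-th moment of $L$-functions attached to newforms for $\SO_{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We order the generic cuspidal automorphic representations of split $\SO_{2n+1}$ over $\Q$ by conductor, with a supercuspidal condition at one auxiliary prime. For every $n\ge1$ we prove an asymptotic formula for the harmonically weighted $(2n+4)$-th moment of their central $L$-values. When oldforms are included, we obtain the whole main term, one secondary term, and an error term with square-root cancellation. The local input is an unconditional computation of the Rankin--Selberg integrals for $\SO_{2n+1}\times\GL_r$, with $r=n+1$ and $r=n+2$, attached to newforms.
\end{abstract}

\maketitle

\section{Introduction}

The newform theory of Atkin--Lehner and Casselman (\cite{Cas73}) identifies the $L$-functions of degree two and given conductor with a basis of a space of automorphic forms. Roberts and Schmidt (\cite{RS07}) found the corresponding theory for $\SO_5$, in which the level structures are the paramodular subgroups. Gross (\cite{Gro15}) and Tsai (\cite{Tsa13}) proposed an extension to $\SO_{2n+1}$, which should account for the symplectic $L$-functions of degree $2n$. Assuming the expected properties of newforms, Cheng (\cite{Che21}) computed their Rankin--Selberg integrals for $\SO_{2n+1}\times\GL_r$ with $r\le n$. He later proved that newforms are unique (\cite{Che25}) and reduced their existence to the supercuspidal case (\cite{Che26}).

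One of the main uses of such a theory is to average over $L$-functions. For these families, Keating and Snaith (\cite{KS00}, see also \cite{CFKRS05}) predict that the mean of the $k$-th power of the central value grows like $(\log N)^{k(k-1)/2}$, where $N$ is the conductor. For $n=1$ and prime level, the case $k=4$ is a theorem of Kowalski, Michel and VanderKam (\cite{KMV00}). Sixth moments have been evaluated in larger families of degree one and two by Conrey, Iwaniec and Soundararajan (\cite{CIS12}) and by Chandee and Li (\cite{CL17}). For $n=2$, Blomer (\cite{Blo19}) and Waibel (\cite{Wai19}) evaluated weighted second moments for holomorphic Siegel modular forms.

In this paper we evaluate the moment of order $k=2n+4$, for every $n$, in the family of all conductors up to a given bound. For $n=2$ this is the eighth moment of the spinor $L$-functions of generic paramodular newforms.

\subsection{Newforms}
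Let $G=\SO_{2n+1}$ be split, let $U$ be a maximal unipotent subgroup, and let $\psi_U$ be its standard non-degenerate character. Over a $p$-adic field, write $K_m$ for the paramodular subgroup of level $\fp^m$ (cf.\ \S\ref{S:groups}). An irreducible generic representation $\pi$ has an $L$-parameter $\phi_\pi$ (\cite{JS04}), whose conductor exponent we denote by $a_\pi$. A \emph{newform} is a nonzero vector in $\pi^{K_{a_\pi}}$. The vectors in $\pi^{K_m}$ with $m>a_\pi$ are the \emph{oldforms}.

\subsection{The family}\label{SS:family}
Fix a finite set $S$ of places of $\Q$ containing $\infty$ and $2$, and a prime $\ell\in S$. Fix a nonzero test function
\[
\eta=\bigotimes_{v\in S}\eta_v,\qquad \eta_v\in C_c^\infty(U(\Q_v)\bs G(\Q_v),\psi_U^{-1}),
\]
such that $\eta_\ell$ generates a supercuspidal representation under right translation. For example, $\overline{\eta_\ell}$ can be a Whittaker function of any generic supercuspidal representation. Let $\|\eta\|$ be the $L^2$-norm. For $N$ prime to $S$ put $K(N)=\prod_{p\notin S}K_{v_p(N)}$, and normalize $\vol(K(1))=1$.

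Let $\pi$ run over the isomorphism classes of globally generic cuspidal representations of $G(\A)$. Put $N_\pi=\prod_{p\notin S}p^{a_{\pi_p}}$, and let $L^S(s,\pi)$ be the standard $L$-function, of degree $2n$, without the factors in $S$. The \emph{harmonic weight} of $\pi$ is
\begin{equation}\label{E:weight}
\omega(\pi)=N_\pi^{n(3-n)/2}\,\vol(K(N_\pi))\sum_{\varphi}\Big|\int_{U(\Q_S)\bs G(\Q_S)}W_\varphi(g)\eta(g)\,dg\Big|^2 .
\end{equation}
Here $\varphi$ runs over an orthonormal basis of the $\pi$-isotypic cusp forms fixed by $K(N_\pi)$, for a fixed Haar measure on $G(\A)$, and $W_\varphi$ is the Whittaker coefficient. These are the weights of the Kuznetsov formula of level $N_\pi$, multiplied by $N_\pi^n$, which is about the covolume of that level. With this normalization, $Y^{n+1}$ is the expected size of the family $N_\pi\le Y$.

\subsection{Main results}
Put
\[
A=(n+2)(2n+3).
\]
This is the Keating--Snaith exponent $k(k-1)/2$ for $k=2n+4$.

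\begin{thm}\label{T:new}
There is a constant $C>0$, depending only on $n$, $S$ and the Haar measures, such that
\[
\sum_{N_\pi\le Y}\omega(\pi)\,|L^S(\tfrac12,\pi)|^{2n+4}\sim C\,\|\eta\|^2\,Y^{n+1}(\log Y)^{A}\qquad(Y\to\infty).
\]
\end{thm}

The result becomes much more precise if $\pi$ is also counted at the levels $dN_\pi$, where it has oldforms. The Rankin--Selberg integrals of these oldforms define a multiplicative function $\kappa_\pi$ on the positive integers prime to $S$ (cf.\ \eqref{E:kappa}). It satisfies
\begin{equation}\label{E:kappabound}
\kappa_\pi(1)=1,\qquad 0\le\kappa_\pi(d)\ll_{n,\e}d^\e\quad\text{uniformly in }\pi .
\end{equation}

\begin{thm}\label{T:old}
For $N$ prime to $S$, put
\[
M(N)=\sum_{N_\pi\mid N}\omega(\pi)\,\kappa_\pi(N/N_\pi)\,|L^S(\tfrac12,\pi)|^{2n+4}.
\]
For every $\phi\in C_c^\infty(0,\infty)$ there are a polynomial $P$ of degree at most $A$ and a constant $c$ such that
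\[
\sum_N M(N)\,\phi(N/Y)=Y^{n+1}P(\log Y)+c\,Y^{\frac n2+1}+O\big(Y^{\frac{n+1}2+\e}\big).
\]
The coefficient of degree $A$ in $P$ is $C'\|\eta\|^2\int_0^\infty\phi(t)t^n\,dt$, where $C'>0$ depends only on $n$, $S$ and the Haar measures.
\end{thm}

\begin{remark}
Neither theorem assumes the Ramanujan conjecture. The supercuspidal condition at $\ell$ is essential to our proof. We do not obtain a power saving for newforms alone, and we do not decide whether $c$ vanishes.
\end{remark}

Both theorems rest on the following local result. The term \emph{$\theta$-tempered} is defined in \S\ref{SS:families}. It covers all tempered generic representations and all local components of our family.

\begin{thm}\label{T:local}
Let $F$ be a $p$-adic field with $p$ odd. Let $\pi$ be a unitary $\theta$-tempered generic representation of $G(F)$, with $\theta<\frac12$.
\begin{itemize}
\item[(1)] We have $\pi^{K_m}=0$ for $m<a_\pi$. The space $\pi^{K_{a_\pi}}$ is a line, spanned by a vector $v_\pi$ with $W_{v_\pi}(1)=1$.
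\item[(2)] Let $r\in\{n+1,n+2\}$, and let $\tau$ be an unramified representation of $\GL_r(F)$ with Satake parameter $X$. The Rankin--Selberg integral \eqref{E:Psi} of the newform is
\[
\Psi_r^{a_\pi}(v_\pi;X)=\vol(U\bs UK_{a_\pi})\,\frac{L(\frac12,\phi_\pi\otimes\phi_\tau)}{L(1,\phi_\tau,\bigwedge^2)} .
\]
\end{itemize}
\end{thm}

Part (1) is the hypothesis of \cite{Che21}, and its vanishing and uniqueness assertions are due to Cheng (\cite{Che25}). We need the existence assertion to know that no $\pi$ is missing from our sums. Part (2) extends the main formula of \cite{Che21} beyond the range $r\le n$.

\subsection{The method}
Let $E$ be the normalized Borel Eisenstein series on $\SO_{2n+4}$ at its center of symmetry, and let $Q$ be the stabilizer of an isotropic vector. The unipotent radical of $Q$ is a quadratic space of dimension $2n+2$. The Fourier coefficient of $E$ at a primitive vector of norm $-N$ is an automorphic function on $\SO_{2n+1}$ of paramodular level $N$. Its inner product with a newform is Soudry's integral (\cite{Sou93}), which gives $L(\frac12,\pi)^{n+2}$. So the sum in Theorem \ref{T:old} is the integral of $|E|^2$ over an expanding translate of $Q(\Q)\bs Q(\A)$. We evaluate this integral by the Rankin--Selberg method. The point of the supercuspidal condition is that it removes every divergent term from the resulting triple product.

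Moments are expressed as norms of restrictions of automorphic forms in the work of Diaconu, Garrett and Goldfeld (\cite{DGG12}). The Rankin--Selberg method without rapid decay is due to Zagier (\cite{Zag81}), and we use Zydor's truncation (\cite{Zyd22}) to apply it in higher rank. Our secondary term has the same origin as the one found by Getz (\cite{Get18}) in counting zeros of quadratic forms. The polynomials of \S\ref{S:RS} are modelled on those of \cite{JPSS81}, \cite{Tsa13} and \cite{Che21}.

\subsection{An outline of the paper}
In \S\ref{S:groups} we describe the paramodular subgroups inside $\SO_{2n+2}$. In \S\ref{S:RS} we study the local integrals. In \S\ref{S:newold} we prove Theorem \ref{T:local} and the bound \eqref{E:kappabound}. The key global result is Proposition \ref{P:key}, proved in \S\ref{S:key}. Theorems \ref{T:new} and \ref{T:old} are deduced in \S\ref{S:proof}.

\subsection{Notation and conventions}
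Unless stated otherwise, $F$ is a finite extension of $\Q_p$ with $p$ odd. Its ring of integers is $\fo$, its maximal ideal is $\fp=\varpi\fo$, and $q=|\fo/\fp|$. The character $\psi$ of $F$ has conductor $\fo$. Globally, $\psi$ is the standard character of $\Q\bs\A$, and $[G]=G(\Q)\bs G(\A)$. Induction is normalized. In local statements we do not distinguish a group from its group of $F$-points.

\section{Paramodular subgroups}\label{S:groups}

\subsection{Orthogonal groups}
Let $V_r$ have basis $e_1,\dots,e_r,f_1,\dots,f_r$ and quadratic form $\langle\sum a_ie_i+b_if_i\rangle=\sum a_ib_i$. Put $(x,y)=\langle x+y\r\rangle-\langle x\rangle-\langle y\rangle$ and $H_r=\SO(V_r)$. Let $V_r^+$ be the span of the $e_i$ and $P_r$ its stabilizer. For $a\in\GL_r$, let $m(a)\in P_r$ act by $a$ on $V_r^+$ and preserve the span of the $f_i$. The similitude $t_N$ multiplies each $e_i$ by $N$ and fixes each $f_i$.

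Write $V=V_{n+1}$, $V^+=V_{n+1}^+$ and $H=H_{n+1}$, and put
\[
x_N=f_{n+1}-Ne_{n+1}=t_Nx_1 .
\]
We take $G$ to be the stabilizer of $x_1$ in $H$. Let $U_H\subset P_{n+1}$ consist of the elements acting on $V^+$ by an upper triangular unipotent matrix $(z_{ij})$. Put $U=U_H\cap G$ and $\psi_U=\psi(z_{12}+\dots+z_{n,n+1})$. The diagonal torus of $G$ consists of the elements $t=m(\diag(t_1,\dots,t_n,1))$, and $\delta$ denotes the modulus of the Borel subgroup of $G$.

The stabilizer of $f_{n+2}$ in $H_{n+2}$ is $Q=H\ltimes u(V)$, where for $z,y\in V$
\[
u(z)e_{n+2}=e_{n+2}+z-\langle z\rangle f_{n+2},\qquad u(z)y=y-(y,z)f_{n+2}.
\]
It is normalized by $a(y)=m(\diag(1,\dots,1,y))\in H_{n+2}$.

\subsection{Lattices}
For $m\ge0$ let $\Lambda_{r,m}=\bigoplus_i(\fo e_i\oplus\fp^mf_i)$, and let $R_{r,m}$ be its stabilizer in $H_r$. We omit $r$ when $r=n+1$. The paramodular subgroup is
\[
K_m=G\cap R_m .
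\]
It consists of the automorphisms in $G$ of $\Lambda_m\cap x_1^\perp$ that act trivially on its discriminant group for the form $\varpi^{-m}(\,,)$. So it is the group $K_{n,m}$ of \cite{Che21}. We give volume one to $K_0$, $R_0$ and $U\cap K_0$. Then $\vol(R_m)=1$, and an inspection of root subgroups gives
\[
c_m:=\vol(U\bs UK_m)=q^{-mn(n-1)/2}\,\vol(K_m).
\]

\begin{lm}\label{L:lattice}
Let $\Lambda\subset V$ be a lattice with dual $\varpi^{-m}\Lambda$, and let $(x_1,\Lambda)=\fp^j$. Then $m\ge2j$, and $\Lambda=g\,\varpi^j\Lambda_{m-2j}$ for some $g\in G$. If moreover $(x_1,V^+\cap\Lambda)=\fp^j$, we can take $g\in G\cap P_{n+1}$.
\end{lm}

\begin{proof}
After scaling we have $j=0$. Then $\varpi^mx_1\in\Lambda$, which forces $m\ge0$. Since $\Lambda$ is spanned by isotropic vectors, it contains an isotropic $y$ with $(x_1,y)=1$. The vectors $y,\varpi^mx_1$ have the same Gram matrix as $e_{n+1},\varpi^mx_1$. They span an orthogonal summand of $\Lambda$ whose complement is isometric to $\Lambda_{n,m}$. This gives an isometry $\Lambda_m\to\Lambda$ fixing $x_1$. Its determinant can be corrected by exchanging $e_1$ and $\varpi^mf_1$.

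Under the last hypothesis, take $y\in V^+$ and match the Lagrangian $V_n^+$ in the two complements. The isometry then preserves $V^+$, so it has determinant one.
\end{proof}

Put $h_j=m(\varpi^jI_{n+1})$, so that $h_j\Lambda_m=\varpi^j\Lambda_{m-2j}$. By the lemma,
\begin{equation}\label{E:cosets}
\{h\in H:(x_1,h\Lambda_m)\subset\fo\}=\bigsqcup_{0\le2j\le m}Gh_jR_m,\qquad G\cap h_jR_mh_j^{-1}=K_{m-2j}.
\end{equation}

\section{Local Rankin--Selberg integrals for $r=n+1$ and $r=n+2$}\label{S:RS}

\subsection{Families of representations}\label{SS:families}
By a \emph{family} we mean the representations
\[
I_s=\sigma_1|\det|^{s_1}\times\dots\times\sigma_k|\det|^{s_k}\rtimes\pi_0\qquad(s\in\C^k)
\]
of $G$, where the $\sigma_i$ and $\pi_0$ are fixed generic discrete series. The associated parameters $\phi_s$ all have the same conductor. Jacquet's integral gives a nonzero Whittaker functional on $I_s$ which is entire in $s$.

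We call $\pi$ \emph{$\theta$-tempered} if it is the generic constituent of some $I_s$ with $\theta\ge{\rm Re}\,s_1\ge\dots\ge{\rm Re}\,s_k\ge0$. Such an $I_s$ is a direct sum of standard modules, exactly one of which is generic. For $\theta<\frac12$ the generic one is irreducible (\cite{Mui01}). So $\pi$ is a direct summand of $I_s$, and $\phi_\pi=\phi_s$. By \cite{CKPSS04}, \cite{JS04} and \cite{MS04}, every finite component of a globally generic cuspidal representation of $G(\A)$ is $\theta$-tempered with $\theta=\frac12-\frac1{4n^2+1}$.

\subsection{The integrals}
Let $\tau$ be a representation of $\GL_r$ induced of Langlands' type. We realize $I(\tau)={\rm Ind}_{P_r}^{H_r}\tau$ on functions $\xi$ such that $a\mapsto|\det a|^{(1-r)/2}\xi(m(a)h)$ lies in the $\psi^{-1}$-Whittaker model of $\tau$ for each $h$.

For $X\in(\C^\times)^r$, let $\tau_X$ be unramified with Satake parameter $X$. Let $W(\cdot\,;X)$ be its spherical Whittaker function with $W(1;X)=1$. Let $\xi_X^m\in I(\tau_X)$ be the $R_{r,m}$-fixed vector with $\xi_X^m(1)=1$. For $h\in H$ put
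\[
\beta_X^m(h)=
\begin{cases}
\xi_X^m(h)&\text{if }r=n+1,\\[2pt]
\displaystyle q^{m(n+1)}\int_{V/V^+}\xi_X^m(u(z)h)\,\psi((z,x_1))\,dz&\text{if }r=n+2,
\end{cases}
\]
where the image of $\Lambda_0$ in $V/V^+$ has volume one. For $\pi$ generic and $v\in\pi^{K_{m-2j}}$, define
\begin{equation}\label{E:Psi}
\Psi_r^{m,j}(v;X)=\int_{U\bs G}W_v(g)\,\beta_X^m(gh_j)\,dg .
\end{equation}
We allow $j>0$ only when $r=n+2$, and we omit $j$ when it is $0$. We also put
\[
\Psi_n^m(v;X)=c_m\int_{Z_n\bs\GL_n}W_v(m(a))\,W(a;X)\,|\det a|^{(1-n)/2}\,da,
\]
where $Z_n$ is the upper triangular unipotent subgroup. Up to the factor $c_m$, this is the integral for $\SO_{2n+1}\times\GL_n$ studied in \cite{Che21}. It is the value at $v\otimes\xi^m_X$ of an $H_n$-invariant functional on $\pi\otimes I(\tau_X)$, and it is a power series in $X$ with constant term $c_mW_v(1)$. The proof of \cite[Lemma 4.2]{Che21} shows that for every generic $\pi$,
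\begin{equation}\label{E:nonzero}
\Psi_n^m(v;\cdot)\neq0\quad\text{for some $m$ and some $v\in\pi^{K_m}$.}
\end{equation}

The integrals \eqref{E:Psi} are Soudry's integrals $\Psi(v\otimes\xi)$ for $r>n$. We recall their properties from \cite{Sou93}, \cite{Sou00}, \cite{JS04} and \cite{Kap15} (cf.\ \cite[Theorem 4.1]{Che21}).
\begin{itemize}
\item[(i)] After $\tau$ is twisted by $|\det|^s$, they converge absolutely for ${\rm Re}\,s\gg0$ and are rational in $q^{-s}$.
\item[(ii)] Let $\iota\in{\rm O}(V_r)$ be $-1$ on $x_1^\perp\subset V$ and $+1$ on the orthogonal complement of that space. Let $M$ be the intertwining operator normalized by Shahidi's exterior square factor. We view $M\xi$ as a function on $H_r\iota^r$, so that $M\xi(\cdot\,\iota^r)\in I(\tau^\vee)$. For unramified $\tau$, up to a nonzero constant,
\[
\Psi\big(v\otimes M\xi(\cdot\,\iota^r)\big)=\gamma(\tfrac12,\phi_\pi\otimes\phi_\tau,\psi)\,\Psi(v\otimes\xi).
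\]
\end{itemize}
The coordinates in these references differ from ours by matrices invertible over $\Z[\frac12]$. This is harmless, since $p$ is odd.

\subsection{Two lemmas}

\begin{lm}\label{L:series}
Each $\Psi_r^{m,j}(v;X)$ is a symmetric power series in $X$, and
\[
\Psi_r^m(v;X_1,\dots,X_{r-1},0)=\Psi_{r-1}^m(v;X_1,\dots,X_{r-1}).
\]
\end{lm}

\begin{proof}
For $h\in H_r$, write $V_r^+\cap h\Lambda_{r,m}=z\varpi^\lambda\fo^r$ with $z\in Z_r$ and $\lambda\in\Z^r$. By Shintani's formula, $\xi_X^m(h)$ vanishes unless $\lambda$ is dominant. In that case it is the Schur polynomial $s_\lambda(X)$ times a number independent of $X$.

The last coordinate on $V_r^+$ is the pairing with $x_1$ if $r=n+1$, and with $f_{n+2}$ if $r=n+2$. This vector pairs integrally with $\Lambda_{r,m}$ and is fixed by every $h$ occurring in the integral. Hence $\lambda_r\ge0$, which gives the first assertion. At $X_r=0$ only the terms with $\lambda_r=0$ remain, and on these we use
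\[
W(\diag(a,1);X',0)=|\det a|^{1/2}\,W(a;X').
\]

Let $r=n+1$. By Lemma \ref{L:lattice}, $\lambda_r=0$ exactly on $(G\cap P_{n+1})K_m$. The modulus of $G\cap P_{n+1}$ is $|\det|^n$, so the integral over this set becomes $\Psi_n^m$.

Let $r=n+2$ and $h=u(z)g$. Then $\lambda_r=0$ exactly when $z\in V^++g\Lambda_m$. For $z\in g\Lambda_m$ the integrand equals $\xi_X^m(g)$. If $V^+\cap g\Lambda_m=a\fo^{n+1}$, the image of $g\Lambda_m$ in $V/V^+$ has volume $q^{-m(n+1)}|\det a|^{-1}$. So $\beta^m_X(g)$ specializes to $\xi^m_{X'}(g)$.
\end{proof}

\begin{lm}\label{L:estimate}
For $r=n+2$, the integral defining $\beta_X^m$ stabilizes on large compact subgroups of $V/V^+$. For both values of $r$, let $|X_i|\le q^\sigma$ with $\sigma\ge0$, and let $k$ lie in a compact subset of $H$. Then $\beta_X^m(tk)$ vanishes unless $|t_1|\ll\dots\ll|t_n|\ll1$, and
\[
\beta_X^m(tk)\ll\delta^{1/2}(t)\,|t_1\cdots t_n|^{\frac12-\sigma-\e}.
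\]
\end{lm}

\begin{proof}
For $r=n+1$ this is the usual bound for Whittaker functions of $\tau_X$, and it holds for every vector of $I(\tau_X)$. Let $r=n+2$ and $\xi=\xi^m_X$. A change of variables gives
\[
\beta_X^m(tk)=q^{m(n+1)}|t_1\cdots t_n|^{-1}\int\xi(t\,u(z)k)\,\psi(-b_{n+1})\,dz,\qquad z=\sum_{i=1}^{n+1} b_if_i .
\]
It suffices to restrict this integral to a compact set independent of $t$ and $k$. The bound for Whittaker functions then applies again.

For small $y\in V_n^+$, the vector $k\xi$ is fixed by the unipotent element $\exp(y\wedge e_{n+1})$ of $P_r$. Moving this element to the left of $t\,u(z)$ multiplies $\xi(t\,u(z)k)$ by $\psi(\pm(z,y))$. Hence $b_1,\dots,b_n$ are bounded on the support.

The variable $b=b_{n+1}$ runs over a negative root subgroup, and the corresponding $\SL_2$ commutes with $t$. By the Bruhat decomposition in this $\SL_2$, for large $|b|$ the value $\xi(t\,u(z)k)$ is unchanged when $b$ is multiplied by a unit close to $1$. So its integral against $\psi(-b)$ over $|b|=q^i$ vanishes for large $i$.
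\end{proof}

\subsection{The polynomials $\Xi$}
Put
\[
L(X)=L(\tfrac12,\phi_\pi\otimes\phi_{\tau_X}),\qquad D(X)=\prod_{i<j}(1-q^{-1}X_iX_j),\qquad\bx=X_1\cdots X_r ,
\]
and define
\[
\Xi_r^{m,j}(v;X)=\frac{\Psi_r^{m,j}(v;X)}{L(X)D(X)} .
\]
We use the same notation for vectors in $I_s$, with $\phi_s$ in place of $\phi_\pi$.

\begin{prop}\label{P:poly}
Let $\pi$ be tempered and generic, and put $a=a_\pi$. Then $\Xi_r^{m,j}(v;X)$ is a polynomial of degree at most $m-a$ in each variable. There is an automorphism $v\mapsto v'$ of $\pi^{K_{m-2j}}$ such that
\begin{equation}\label{E:FE}
\Xi_r^{m,j}(v';X^{-1})=\bx^{a-m}\,\Xi_r^{m,j}(v;X).
\end{equation}
The first assertion also holds for every $I_s$, and the coefficients are entire in $s$.
\end{prop}

\begin{proof}
Let $k\in{\rm O}(\Lambda_{r,m})$ have determinant $(-1)^r$. The Gindikin--Karpelevich computation of \cite[Lemma 6.4]{Che21}, which does not use $r\le n$, gives
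\[
M\xi_X^m(hk)=\bx^m\,D(X)D(X^{-1})^{-1}\,\xi^m_{X^{-1}}(h).
\]
By Lemma \ref{L:lattice} we have $h_j\iota^r\in H k$ and $\iota^rh_j\in Gh_jk$ for a suitable such $k$. The $\epsilon$-factor of $\phi_\pi\otimes\phi_{\tau_X}$ at $\frac12$ is $\pm\bx^a$. So (ii), applied to the translate of $\xi_X^m$ by $h_j$, gives \eqref{E:FE} as an identity of rational functions on each line $X=y\alpha$ with $|\alpha_i|=1$.

Since $\pi$ is tempered, $W_v(tk)\ll\delta^{1/2}(t)|t_1\cdots t_n|^{-\e}$ for $k\in K_0$. By Lemma \ref{L:estimate}, $\Xi_r^{m,j}(v;y\alpha)$ is holomorphic for $|y|<q^{1/2}$. By \eqref{E:FE} it is also holomorphic for $|y|>q^{-1/2}$, and it is $O(|y|^{r(m-a)})$ at infinity. So the power series $\Xi_r^{m,j}(v;X)$ has only finitely many homogeneous terms. Now \eqref{E:FE} bounds its degree in each variable.

In a family, each coefficient of the power series is a finite combination of values of Whittaker functions and coefficients of $1/L$. It is therefore entire in $s$. The coefficients that vanish for all imaginary $s$ vanish identically.
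\end{proof}

\subsection{A Kirillov model}\label{SS:Kirillov}
In this subsection $F$ is any local field of characteristic zero, $r=n+2$, and $\tau$ is irreducible and tempered. For $\xi\in I(\tau)$, $h\in H$ and $N\in F^\times$, put
\[
B_\xi(h,N)=\int_{V/V^+}\xi\big(u(z)\,t_Nht_N^{-1}\big)\,\psi((z,x_N))\,dz,
\]
understood as an $L^2$ Fourier transform in $z$. For $p$ odd and $N\in\varpi^m\fo^\times$ with $m\ge0$, conjugation by $t_N$ shows that
\begin{equation}\label{E:Bbeta}
B_{\xi_X^0}(h,N)=\beta_X^m(h).
\end{equation}
The map $(Gh,N)\mapsto x=t_Nh^{-1}x_1$ is a bijection onto the set of anisotropic vectors in $V$. Under it, $dx$ is a constant multiple of $|N|^n\,dh\,dN$.

\begin{lm}\label{L:Kirillov}
\begin{itemize}
\item[(1)] Up to a positive constant depending only on $F$ and $n$, the invariant norm is
\[
\|\xi\|^2=\int_{F^\times}\int_{U\bs H}|B_\xi(h,N)|^2\,|N|^{-n(n-1)/2}\,dh\,dN .
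\]
\item[(2)] The element $u(z)$ multiplies $B_\xi(h,N)$ by $\psi(-(z,x))$. An element $\gamma\in H$ replaces $h$ by $ht_N^{-1}\gamma t_N$. If $\tau$ has trivial central character, then
\[
B_{a(y)\xi}(h,N)=|y|^{(n+1)(n-2)/2}\,B_\xi\big(h\,m(y^{-1}I_{n+1}),Ny^{-2}\big).
\]
\item[(3)] Let $b\in C_c^\infty(U\bs H,\psi_U^{-1})$ and $\chi\in C_c^\infty(F^\times)$. There is $\xi$ with $B_\xi(h,N)=b(h)\chi(N)$ which vanishes outside $P_rQ$, and whose values on $Q$ lie in the compactly supported part of the Kirillov model of $\tau$. It belongs to an entire family $\xi_s\in I(\tau|\det|^s)$ of such vectors, all with the same restriction to $Q$.
\end{itemize}
\end{lm}

\begin{proof}
The group $Q$ has a dense open orbit on $P_r\bs H_r$, and $P_r\cap Q$ maps onto the mirabolic subgroup of $\GL_r$. The invariant norm on $\tau$ is the $L^2$-norm in the Kirillov model (\cite{Ber84}, \cite{Bar03}). Hence
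\[
\|\xi\|^2=\int_{U_H\bs H}\int_{V/V^+}|\xi(u(z)h)|^2\,dz\,dh .
\]
Take the Fourier transform in $z$. The dual variable runs over $x_1+V^+$. The $U_H$-orbits on this space are the sets $x_N+V_n^+$, and the stabilizer of $x_N$ is $t_NUt_N^{-1}$. The similitude $t_N$ scales the measure on $U_H$ by $|N|^{n(n+1)/2}$ and the measure on the orbit by $|N|^n$. This gives (1).

Part (2) follows from the definitions. For the last formula, use the central element $m(yI_r)=m(yI_{n+1})a(y)$ of the Levi subgroup and the identity $m(yI_r)^{-1}t_N=y\,t_{Ny^{-2}}$.

For (3), invert the Fourier transform. The resulting function $\xi(u(z)h)$ has compact support in $h\in U_H\bs H$ and is Schwartz in $z\in V/V^+$. The Kirillov model of $\tau$ contains all smooth compactly supported functions, and in the archimedean case this inclusion is continuous (\cite{Jac10}). So we have a Schwartz section over the open orbit. Its extension by zero is smooth, for every twist of $\tau$.
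\end{proof}

\section{Newforms and oldforms}\label{S:newold}

\subsection{Newforms of tempered representations}
In this subsection $\pi$ is tempered and generic, and $a=a_\pi$. We use the multiplicity one theorem for pairs $\SO_{k+1}\supset\SO_k$ (\cite{AGRS10}, \cite{Wal12}). For the first lemma, compare \cite{Che25}.

\begin{lm}\label{L:inj}
If $v\in\pi^{K_m}$ is nonzero, then $\Psi_n^m(v;\cdot)\ne0$.
\end{lm}

\begin{proof}
The function $h\mapsto\langle\pi(h)v,v\rangle$ on $H_n$ is nonzero and bi-invariant under $R_{n,m}$. It is integrable against tempered matrix coefficients (\cite{II10}). So its spherical transform is nonzero on an open set of unitary $X$. For such $X$, integration of matrix coefficients gives an $H_n$-invariant functional on $\pi\otimes I(\tau_X)$ that is nonzero at $v\otimes\xi_X^m$. For $X$ in general position, $I(\tau_X)$ is irreducible, and the Rankin--Selberg functional is nonzero (cf.\ \cite[Lemma 4.2]{Che21}). By multiplicity one, the two functionals are proportional.
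\end{proof}

\begin{prop}\label{P:exist}
The space $\pi^{K_m}$ is zero for $m<a$ and has dimension one for $m=a$.
\end{prop}

\begin{proof}
Take $r=n+1$. By Lemmas \ref{L:series} and \ref{L:inj}, the map $v\mapsto\Xi_r^m(v;\cdot)$ is injective. In view of Proposition \ref{P:poly}, it remains to show that $\pi^{K_a}\ne0$.

Let $\cR=\C[X_1^{\pm1},\dots,X_r^{\pm1},\bx^{1/2}]$ be the coordinate ring of the maximal torus of ${\rm Spin}_{2r}(\C)$, and let $\cW$ be the Weyl group. Let $\cM\subset\cR$ be the span of the elements
\[
\bx^{(a-m)/2}\,\Xi_r^m(v;X)\qquad(m\ge0,\ v\in\pi^{K_m}).
\]
We claim that $1\in\cM$.

The choice of $\bx^{1/2}$ extends $I(\tau_X)$ to an unramified principal series of the adjoint group ${\rm PGSO}_{2r}$. The translate of $\xi_X^0$ by $t_\varpi^{-m}$ is a constant multiple of $\bx^{-m/2}\xi_X^m$. By Lemma \ref{L:lattice}, $\cM$ is therefore spanned by the functions
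\[
\frac{\bx^{a/2}\,\Psi(v\otimes h\xi_X^0)}{L(X)D(X)}\qquad(v\in\pi,\ h\in{\rm PGSO}_{2r}(F)).
\]
It has the following four properties.
\begin{itemize}
\item[(a)] $\cM$ is an $\cR^\cW$-module, by the Satake isomorphism.
\item[(b)] $\cM$ is stable under $X\mapsto X^{-1}$, by \eqref{E:FE}.
\item[(c)] For every signed permutation $w$ there is a rational function $c_w$ with $w\cM=c_w\cM$. If $w\in\cW$, then $w\Xi=c_w\Xi$ for each $\Xi\in\cM$.
\item[(d)] The elements of $\cM$ have no common zero with all $|X_i|\le1$.
\end{itemize}
For (c), let $X$ be unitary and in general position. Then $I(\tau_{wX})$ is irreducible. It is isomorphic to $I(\tau_X)$ if $w\in\cW$, and to the conjugate of $I(\tau_X)$ by $\iota$ otherwise. Since $\iota$ centralizes $G$, multiplicity one gives (c).

For (d), note that at such a point $LD$ is finite and nonzero. The functional $\Psi$ converges on all of $\pi\otimes I(\tau_X)$, by the proof of Lemma \ref{L:estimate}. It is nonzero, because every element of $C_c^\infty(U\bs G,\psi_U^{-1})$ is the restriction of a section. Finally, $I(\tau_X)$ is an unramified standard module of an adjoint group, so it is generated by $\xi_X^0$ (\cite{Kat82}).

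Let $\Theta$ be the greatest common divisor of $\cM$ in $\cR$. By (b) and (d), for unitary $\alpha$ the function $y\mapsto\Theta(y^2\alpha)$ has no zero on $\C^\times$, so it is a monomial. Thus $\Theta$ is homogeneous. By (d) it then has no zero at all, so it is a unit. It follows that each $c_w$ is a unit.

For $w\in\cW$, property (b) gives $c_w(X^{-1})=c_w(X)$, so $c_w$ is constant. Evaluation at the identity, using (d), gives $c_w=1$. Hence $\cM$ is an ideal of $\cR^\cW$. By (c) its zero set is stable under all signed permutations, so by (d) it is empty. This proves the claim.

Write $1=\sum_m\bx^{(a-m)/2}\,\Xi_r^m(v_m;X)$, and let $m\ge a$ be the largest index with $v_m\ne0$. By Lemmas \ref{L:series} and \ref{L:inj}, the coefficient of $X_r^{(a-m)/2}$ on the right is nonzero. Hence $m=a$.
\end{proof}

\subsection{A Plancherel formula for oldforms}
From now on $r=n+2$. Let $\Delta(X)=\prod_{i<j}(1-X_i/X_j)(1-X_iX_j)$. On the compact torus $|X_i|=1$, put
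\[
d\nu(X)=|\Delta(X)/D(X)|^2\,dX .
\]

\begin{prop}\label{P:Planch}
Let $\pi$ be unitary and $\theta$-tempered, with $\theta<\frac12$. There is a constant $c(\pi)>0$ such that
\begin{equation}\label{E:Planch}
\int|\Psi_r^{m,j}(v;X)|^2\,d\nu(X)=c(\pi)\,q^{-mn(n+1)/2}\,\vol(K_{m-2j})\,\|v\|^2
\end{equation}
for all $0\le2j\le m$ and all $v\in\pi^{K_{m-2j}}$. If $\pi$ is the generic summand of $I_s$ as in \S\ref{SS:families}, then $\pi^{K_m}=I_s^{K_m}$ for every $m$.
\end{prop}

\begin{proof}
The squared norm of $\xi_X^0$ is a constant multiple of $L(1,\tau_X\times\tau_X^\vee)$. So Macdonald's Plancherel formula says that $\int\langle\gamma\xi_X^0,\xi_X^0\rangle\,d\nu(X)$ is a constant multiple of the characteristic function of $R_{r,0}$, as a function of $\gamma\in H_r$. Apply this to $u(z)\gamma$ with $\gamma\in H$, and take the Fourier transform in $z$. By Lemma \ref{L:Kirillov}, for almost all $x=t_Nh^{-1}x_1$ we get
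\begin{multline*}
|N|^{-n(n+1)/2}\iint_{U\bs G}B_{\xi_X^0}(g'ht_N^{-1}\gamma t_N,N)\,\overline{B_{\xi_X^0}(g'h,N)}\,dg'\,d\nu(X)\\
=c\,\mathbf 1_{\Lambda_0}(x)\,\mathbf 1_{R_0}(\gamma).
\end{multline*}
There are countably many cosets $\gamma R_0$, so for almost all $x$ this holds for all $\gamma$ at once. By \eqref{E:Bbeta}, it then holds for all $x$ with $N\in\fo\smallsetminus\{0\}$. In particular, for $g\in G$,
\begin{equation}\label{E:delta}
\iint_{U\bs G}\beta_X^m(g'gh_j)\,\overline{\beta_X^m(g'h_j)}\,dg'\,d\nu(X)=c\,q^{-mn(n+1)/2}\,\mathbf 1_{K_{m-2j}}(g).
\end{equation}

By the Whittaker--Plancherel theorem (\cite{Del13}, \cite{SV17}), $L^2(U\bs G,\psi_U)$ is the direct integral of the generic tempered representations with respect to the Plancherel measure of $G$. Lemma \ref{L:estimate} shows that $\beta_X^m(\cdot\,h_j)$ is a Harish-Chandra Schwartz function, so its spectral transform is given by the integrals \eqref{E:Psi}. Comparing the Fourier transforms of the two sides of \eqref{E:delta}, we obtain \eqref{E:Planch} for almost every generic tempered $\pi$.

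Now fix a family. Define $\Psi'$ on $I_s^\vee$ like $\Psi$, with $\psi^{-1}$ in place of $\psi$. By Proposition \ref{P:poly}, the bilinear forms
\[
\int\Psi_r^{m,j}(v;X)\,\Psi_r'^{\,m,j}(v^\vee;X^{-1})\,d\nu(X)
\]
on the $K_{m-2j}$-fixed vectors of $I_s\times I_s^\vee$ are holomorphic in the strip $|{\rm Re}\,s_i|<\frac12$. For almost all imaginary $s$, they equal
\[
c(s)\,q^{-mn(n+1)/2}\,\vol(K_{m-2j})\,\langle v,v^\vee\rangle ,
\]
with $c(s)$ independent of $m$ and $j$. This is an analytic condition, so it holds throughout the strip.

Let $\pi$ be the generic summand of $I_s$, and suppose that it is unitary. The two Whittaker functionals factor through $\pi$ and $\pi^\vee\cong\overline\pi$. So we obtain \eqref{E:Planch} with $c(\pi)$ a nonzero multiple of $c(s)$. By \eqref{E:nonzero} and Lemma \ref{L:series}, the left side of \eqref{E:Planch} is positive for some $v$. Hence $c(\pi)>0$ and $c(s)\ne0$. The bilinear forms are therefore non-degenerate, and the non-generic summands of $I_s$ have no paramodular vectors.
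\end{proof}

\subsection{Proof of Theorem \ref{T:local}}
The dimension of $I_s^{K_m}$ does not depend on $s$, and $I_s$ is irreducible and tempered for general imaginary $s$. So Propositions \ref{P:exist} and \ref{P:Planch} give the dimensions in (1). For $v\in\pi^{K_a}$, the polynomial $\Xi_r^a(v;X)$ is constant by Proposition \ref{P:poly}. By Lemma \ref{L:series} it equals $c_aW_v(1)$. By \eqref{E:Planch} this is nonzero when $v\ne0$. Both parts follow.\qed

\subsection{The weights of oldforms}
Keep the hypotheses of Theorem \ref{T:local}, and normalize $\|v_\pi\|=W_{v_\pi}(1)=1$. For unitary $X$, put
\begin{equation}\label{E:Hm}
\cH_m(X)=q^{mn(n+1)/2}\int_{G\bs H}\sum_v\Big|\int_{U\bs G}W_v(g)\,\beta_X^m(gh)\,dg\Big|^2dh,
\end{equation}
where $v$ runs over an orthonormal basis of $\pi$. By Lemma \ref{L:Kirillov} (2), $\beta_X^m$ is supported on the set \eqref{E:cosets}. Hence
\[
\cH_m(X)=q^{mn(n+1)/2}\sum_{0\le2j\le m}\vol(K_{m-2j})^{-1}\sum_v|\Psi_r^{m,j}(v;X)|^2,
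\]
where $v$ now runs over an orthonormal basis of $\pi^{K_{m-2j}}$. Theorem \ref{T:local} gives $\cH_m=0$ for $m<a$, and
\begin{equation}\label{E:Ha}
\cH_a(X)=q^{an(3-n)/2}\,\vol(K_a)\,|L(X)D(X)|^2 .
\end{equation}
For a global $\pi$ and a prime $p\notin S$, we use $\pi_p$ to define
\begin{equation}\label{E:kappa}
\kappa_\pi(p^d)=\frac{\cH_{a+d}(1,\dots,1)}{\cH_a(1,\dots,1)} .
\end{equation}

\begin{lm}
We have $\kappa_\pi(p^d)\ll(1+d)^{O(1)}$, with constants depending only on $n$. In particular \eqref{E:kappabound} holds.
\end{lm}

\begin{proof}
By Proposition \ref{P:poly}, $k_d=\cH_{a+d}/\cH_a$ is a non-negative trigonometric polynomial of degree at most $d$ in each variable. By \eqref{E:Planch},
\[
\frac{\int k_d\,\cH_a\,d\nu}{\int\cH_a\,d\nu}=\sum_{j\ge0}\dim\pi^{K_{a+d-2j}}\le(1+d)^{r+1}.
\]
The inequality holds because $\Xi_r^m$ is injective and has degree at most $m-a$ in each variable. The measure $\cH_a\,d\nu$ is proportional to $|L|^2|\Delta|^2\,dX$, and $|L|$ is bounded above and below in terms of $n$ and $\theta$. So every Fourier coefficient of $k_d|\Delta|^2$ is $O((1+d)^{r+1})$. Finally, $k_d(1,\dots,1)$ is a fixed multiple of the derivative of order $2r(r-1)$ of $k_d|\Delta|^2$ at the identity, taken in a regular direction.
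\end{proof}

\section{A key construction}\label{S:key}
We now work over $\Q$, with $r=n+2$. The group $H_r$ has $r(r-1)$ positive roots, and
\[
A=r+2r(r-1).
\]
We write $\mathbf h(h)$ for the logarithm of the torus part in the Iwasawa decomposition of $h\in H_r(\A)$, taken with respect to a standard maximal compact subgroup $\mathbf K$. Parabolic subgroups are standard, and a subscript $P$ denotes the constant term along $P$.

\subsection{The Eisenstein series}\label{SS:Eis}
Let $\Pi$ be the smooth representation of $H_r(\A)$ induced from the trivial character of the Borel subgroup $B$. Let $E(\xi,\lambda)$ be the Borel Eisenstein series (see \cite{Lap08} for smooth sections). It is holomorphic near $\lambda=0$. The intertwining operator of a simple reflection is $-1$ on the corresponding wall. So, by the functional equations, $E(\xi,\lambda)$ vanishes on every root hyperplane. We may therefore define
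\[
E(\xi)=\Big(\prod_{\alpha>0}\zeta^S(1+\langle\lambda,\alpha\rangle)\,E(\xi,\lambda)\Big)\Big|_{\lambda=0}.
\]
This is a continuous equivariant map from $\Pi$ to the space of automorphic forms.

\begin{lm}\label{L:constant}
For $a$ in the split component $A_P$ of $P$, the function $\delta_P^{-1/2}(a)E(\xi)_P(ah)$ is a polynomial in $\log a$ of degree at most $r(r-1)$. For $P=B$ and $h\in\mathbf K$, its part of degree $r(r-1)$ is a fixed nonzero multiple of $\xi(h)\prod_{\alpha>0}\alpha(\log a)$.
\end{lm}

\begin{proof}
The value at $\lambda=0$ is obtained by applying a differential operator of order $r(r-1)$ in $\lambda$ to $E(\xi,\lambda)$. This gives the bound on the degree. Along $B$, the part of top degree involves the intertwining operators only through their values ${\rm sgn}(w)$ at $\lambda=0$. The lowest term of $\sum_w{\rm sgn}(w)a^{w\lambda}$ is a nonzero multiple of $\prod_{\alpha>0}\langle\lambda,\alpha\rangle\,\alpha(\log a)$.
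\end{proof}

Let $\tau=1\boxplus\dots\boxplus1$ on $\GL_r(\A)$. Taking Whittaker coefficients on $\GL_r$ identifies $\Pi$ with $\bigotimes_vI(\tau_v)$. Then $E(\xi)$ is the value at $s=0$ of
\begin{equation}\label{E:Siegel}
\zeta^S(1+2s)^{r(r-1)/2}\sum_{\gamma\in P_r(\Q)\bs H_r(\Q)}\varphi_s(\gamma h).
\end{equation}
Here $\xi_s\in I(\tau|\det|^s)$ is any holomorphic family through $\xi$, and $\varphi_s$ is the section which is automorphic on $\GL_r$ and has Whittaker coefficient $\xi_s$.

We call $\xi_\ell\in I(\tau_\ell)$ \emph{cuspidal} if it is given by Lemma \ref{L:Kirillov} (3), and each function $g\mapsto b(gh)$ is zero or generates a supercuspidal representation of $G(\Q_\ell)$.

\begin{prop}\label{P:key}
Let $\xi=\bigotimes\xi_v$ with $\xi_\ell$ cuspidal, and put
\[
\cP(Y)=\int_{\widehat\Z^\times}\int_{[Q]}\big|E(\xi)\big(h\,a(u\sqrt Y)\big)\big|^2\,dh\,du .
\]
Then, as $Y\to\infty$,
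\[
\cP(Y)=P(\log Y)+c\,Y^{-n/2}+O\big(Y^{-\frac{n+1}2+\e}\big),
\]
where $P$ is a polynomial of degree at most $A$. Its coefficient of degree $A$ is $C_0\|\xi\|^2$, with $C_0>0$ independent of $\xi$.
\end{prop}

\subsection{Some lemmas}
For an isotropic subspace $W\subset V_r$, let $N_W$ be the unipotent group acting trivially on $W$ and on $W^\perp/W$.

\begin{lm}\label{L:Jacquet}
Let $W\ne0$ be an isotropic subspace of $V_r(\Q_\ell)$ orthogonal to $f_r$. Then a cuspidal vector has zero image in the $N_W$-coinvariants of $I(\tau_\ell)$.
\end{lm}

\begin{proof}
By Lemma \ref{L:Kirillov}, the cuspidal vectors lie in a $Q$-submodule that is the space of compactly supported sections of an equivariant sheaf on the anisotropic vectors of $V$. On the fibre at $x$, the element $u(z)$ acts by $\psi(-(z,x))$, and the stabilizer $H_x\cong G$ acts by a supercuspidal representation. We show that this module has no coinvariants under $N_W\cap Q$.

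Let $W_1$ be the image of $W$ in $f_r^\perp/\Q_\ell f_r=V$. After conjugating by $u(V)$, we have $W=W_1$ or $W=W_1\oplus\Q_\ell f_r$. If $W_1=0$, then $N_W=u(V)$, and the claim holds because $x\ne0$.

Otherwise $N_W$ contains $u(W_1)$ and the subgroup $N_{W_1}$ of $H$. Taking coinvariants under $u(W_1)$ restricts the sheaf to $W_1^\perp$. For $x\in W_1^\perp$, the stabilizer of $x$ in $N_{W_1}$ is the unipotent radical of a proper parabolic subgroup of $H_x$. So it has no coinvariants in the fibre. The localization principle (\cite[\S6]{BZ76}) completes the proof.
\end{proof}

Let $\cC=Q\bs H_r$ be the cone of nonzero isotropic vectors, where $Qh$ corresponds to $h^{-1}f_r$. For a Schwartz function $\Phi$ on $V_r(\A)$, put
\[
\cE(h,w)=\int_0^\infty\sum_{x\in\cC(\Q)}\Phi(t\,h^{-1}x)\,t^{w+r-1}\,d^\times t ,
\]
with $t$ acting at the real place. This degenerate Eisenstein series converges for ${\rm Re}\,w>r-1$. Its residue at $w=r-1$ is a constant function, equal to a fixed positive multiple of $\int_{\cC(\A)}\Phi$.

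\begin{lm}\label{L:theta}
The series $\cE(\cdot,w)$ continues to ${\rm Re}\,w>0$, as a function with values in a space of functions of uniform moderate growth. Its only possible poles are simple poles at $w=r-1$ and $w=1$. It decays rapidly in vertical strips.
\end{lm}

\begin{proof}
Let $\Theta(g,h)=\sum_{x\in V_r(\Q)}(\rho(g)\Phi)(h^{-1}x)$ be the theta series for $\SL_2\times H_r$, where $\rho$ is the Weil representation. Its constant term at $g=\diag(t,t^{-1})$ is
\[
t^r\,\Phi(0)+t^r\sum_{x\in\cC(\Q)}\Phi(t\,h^{-1}x).
\]
Normalize the Casimir operator $\Omega$ of $\SL_2$ to act on constant terms by $(t\partial_t-1)^2$, and put $\Theta'=(\Omega-(r-1)^2)\Theta$. This operator removes the term $x=0$. So $\Theta'$ is rapidly decreasing in $g\in[\SL_2]$, and each of its seminorms has uniform moderate growth in $h$. If $\Theta'_0(t,h)$ is its constant term, then
\[
(w^2-(r-1)^2)\,\cE(h,w)=\int_0^\infty\Theta'_0(t,h)\,t^{w-1}\,d^\times t .
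\]
The residual spectrum of $[\SL_2]$ consists of the constants. So the equidistribution of closed horocycles (\cite{Sar81}, \cite{Str13}) shows that $\Theta'_0(t,h)$ is the mean of $\Theta'(\cdot,h)$ plus $O(t^{1-\e})$ as $t\to0$. The implied constant is bounded by a fixed Sobolev norm. This gives the continuation and the poles. Rapid decay follows because the Euler operator on $\Phi$ multiplies $\cE$ by $-(w+r-1)$.
\end{proof}

\subsection{Proof of Proposition \ref{P:key}}
We divide the proof into four steps.

\subsubsection{The choice of $\Phi$}
By the theorem of Dixmier and Malliavin (\cite{DM78}), there is a finite decomposition
\[
\xi_\infty\otimes\overline{\xi_\infty}=\sum_i\varphi_i*\zeta_i,\qquad\varphi_i\in C_c^\infty(H_r(\R)),\quad\zeta_i\in\Pi_\infty\widehat\otimes\,\overline{\Pi_\infty},
\]
for the diagonal action. Tensor $\zeta_i$ with the finite part of $\xi\otimes\overline\xi$ and apply $E\otimes\overline E$. This gives an automorphic form on $H_r\times H_r$. Let $\cF_i$ be its restriction to the diagonal, and let $\cF_{i,P}$ be the restriction of its constant term along $P\times P$.

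Let $J=\prod J_p$ be an open compact subgroup fixing $\xi$, with $J_p=R_{r,0}$ outside a finite set $S'\supset S$. Choose $\Phi_i=\bigotimes_v\Phi_{i,v}$ as follows.
\begin{itemize}
\item For $p\notin S'$, it is the characteristic function of $\Lambda_{r,0}$.
\item For $p\in S'$, its restriction to $\cC(\Q_p)$ is the characteristic function of $\Z_p^\times J_pf_r$.
\item At infinity, $\Phi_{i,\infty}(h^{-1}f_r)=\int_{Q(\R)}\varphi_i(h'h)\,dh'$.
\end{itemize}
Let $\cE_i$ be the associated series. We omit the index $i$ in the next two steps.

\subsubsection{The constant terms}
Let $P$ be a proper parabolic subgroup, and let $W$ be the smallest member of its isotropic flag. An element $a\in A_P$ acts on $W$ by a scalar $a_1$. We claim that
\begin{equation}\label{E:exponent}
\cF_P(ah)\,\cE_P(ah,w)=a_1^{\,r-1-w}\,\cF_P(ah)\,\cE_P(h,w).
\end{equation}
It suffices to prove this for ${\rm Re}\,w>r-1$.

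Suppose that some $x\in\cC(\Q)\cap W^\perp$ contributes to $\cE_P(h,w)$ or to $\cE_P(ah,w)$. Then $(h_\ell k)^{-1}W$ is orthogonal to $f_r$ for some $k\in J_\ell$. By Lemma \ref{L:Jacquet}, $\cF_P$ vanishes on $A_Ph$. So on both sides of \eqref{E:exponent} we may keep only the vectors $x\notin W^\perp$.

The $N_W$-orbits on these vectors are the fibres $\cC_y$ of the map to $W^*\smallsetminus\{0\}$. Their contribution to the constant term is the Mellin transform of
\[
j(t,h)=\sum_{0\ne y\in W^*(\Q)}\int_{\cC_y(\A)}\Phi(t\,h^{-1}x)\,dx .
\]
This function is already left invariant under the unipotent radical of $P$. The map $x\mapsto a_1\cdot ax$ preserves each fibre. It scales the invariant measure on $\cC$, and hence the measure on each fibre, by $a_1^{2r-2}$. Therefore $j(t,ah)=a_1^{2r-2}j(a_1t,h)$, which gives \eqref{E:exponent}.

\subsubsection{The triple product}
Fix a sufficiently regular $T$. With Arthur's characteristic functions $\tau_P$ and $\widehat\tau_R^P$, put
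\[
\Lambda^{T,P}(h,w)=\sum_{R\subset P}(-1)^{\dim A_R/A_P}\sum_{\gamma\in R(\Q)\bs P(\Q)}\widehat\tau_R^P(\mathbf h(\gamma h)-T)\,\cF_R(\gamma h)\,\cE_R(\gamma h,w).
\]
This is the truncation of \cite{Zyd22} for the diagonal subgroup $H_r\subset H_r^3$. It carries functions of uniform moderate growth continuously to functions that decrease rapidly on $[M_P]^1\times\mathbf K$, where $M_P$ is the Levi subgroup. Langlands' combinatorial lemma gives the inversion formula (cf.\ \cite{Art80})
\[
\cF(h)\,\cE(h,w)=\sum_P\sum_{\gamma\in P(\Q)\bs H_r(\Q)}\tau_P(\mathbf h(\gamma h)-T)\,\Lambda^{T,P}(\gamma h,w).
\]
By \eqref{E:exponent} and Lemma \ref{L:constant}, for $a\in A_P$ we have
\[
\int_{[M_P]^1\times\mathbf K}\Lambda^{T,P}(amk,w)\,dm\,dk=\delta_P(a)\,a_1^{\,r-1-w}\,p_P(\log a,w).
\]
Here $p_P$ is a polynomial of degree at most $2r(r-1)$ in $\log a$. Its coefficients are continuous linear functionals of $\cE(\cdot,w)$.

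The linear form $\log a_1$ is positive on the closed positive chamber, away from the origin. So for ${\rm Re}\,w>r-1$ every term of the inversion formula is absolutely integrable, and
\begin{equation}\label{E:triple}
I(w):=\int_{[H_r]}\cF(h)\,\cE(h,w)\,dh=\sum_P\int_{A_P}\tau_P(\log a-T)\,a_1^{\,r-1-w}\,p_P(\log a,w)\,da .
\end{equation}
A monomial of degree $d$ in $\log a$ contributes an exponential in $w$ times a polynomial in $(w-r+1)^{-1}$ of degree at most $d+\dim A_P$. By Lemma \ref{L:theta}, $I(w)$ therefore continues to ${\rm Re}\,w>0$, with rapid decay in vertical strips. It has a pole of order at most one at $w=1$, a pole of order at most $A+1$ at $w=r-1$, and no other poles.

Only $P=B$ can contribute to the pole of order $A+1$. Note that
\[
\int_{A_B}\tau_B(\log a)\,a_1^{-z}\prod_{\alpha>0}\alpha(\log a)^2\,da
\]
is a positive multiple of $z^{-A}$. So, by Lemma \ref{L:constant}, the leading coefficient of $I_i(w)$ is a fixed positive multiple of
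\begin{equation}\label{E:leading}
\langle\zeta_i\rangle\,\|\xi_{\rm fin}\|^2\int_{\cC(\A)}\Phi_i .
\end{equation}
Here $\langle\cdot\rangle$ is the invariant pairing on $\Pi_\infty\widehat\otimes\,\overline{\Pi_\infty}$.

\subsubsection{Unfolding}
The absolute convergence in \eqref{E:triple} also holds with a non-negative majorant of $\Phi_i$. So we may unfold $\cE_i$. Let $v_J$ be the volume of $\widehat\Z^\times Jf_r$ in $\cC(\A_{\rm fin})$. Separating the imprimitive vectors outside $S'$, we obtain
\[
\sum_iI_i(w)=v_J\,\zeta^{S'}(w+r-1)\int_0^\infty\cP(y^2)\,y^{r-1-w}\,d^\times y\qquad({\rm Re}\,w>r-1).
\]
Since $r\ge3$, the zeta factor and its inverse are bounded for ${\rm Re}\,w>0$. Apply Mellin inversion and move the contour to ${\rm Re}\,w=\e$. The pole at $w=r-1$ gives $P(\log Y)$, and the pole at $w=1$ gives $cY^{-n/2}$. The remaining integral is $O(Y^{(1-r+\e)/2})$.

Finally, we have
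\[
\int_{\cC(\A)}\Phi_i=v_J\,\zeta^{S'}(2r-2)\int\varphi_i\qquad\text{and}\qquad\sum_i\langle\zeta_i\rangle\int\varphi_i=\|\xi_\infty\|^2 .
\]
So \eqref{E:leading} gives the asserted leading coefficient.\qed

\section{Proof of the main results}\label{S:proof}

\subsection{The moment with oldforms}
We prove Theorem \ref{T:old}. Every real test function is a difference of squares of test functions. So we may assume that
\[
\phi(t)\,t^{n(n+1)/2}=\chi_\infty(t)^2
\]
with $\chi_\infty\in C_c^\infty(0,\infty)$ real. For finite $v\in S$, let $\chi_v$ be the characteristic function of $\Z_v^\times$.

For $v\in S$, choose a smooth local section $\sigma$ of $H(\Q_v)\to G(\Q_v)\bs H(\Q_v)$. Choose a function $b_v^0$ of $L^2$-norm one, smooth and compactly supported on the domain of $\sigma$. Put
\[
b_v(g\,\sigma(y))=\eta_v(g)\,b_v^0(y).
\]
Let $\xi_v$ be attached to $b_v$ and $\chi_v$ by Lemma \ref{L:Kirillov} (3). For $p\notin S$, let $\xi_p=\xi^0_{(1,\dots,1)}$. Then $\xi_\ell$ is cuspidal. By Lemma \ref{L:Kirillov} (1), $\|\xi\|^2$ is a fixed positive multiple of $\|\eta\|^2\int\phi(t)t^n\,dt$. So the theorem follows from Proposition \ref{P:key} and the next lemma.

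\begin{lm}\label{L:spectral}
For compatible Haar measures, we have $\cP(Y)=Y^{-n-1}\sum_NM(N)\,\phi(N/Y)$.
\end{lm}

\begin{proof}
Put $\xi'=a(u\sqrt Y)\xi$, and let
\[
E_x(h)=\int_{[V]}E(\xi')(u(z)h)\,\psi((z,x))\,dz\qquad(x\in V(\Q),\ h\in H(\A)).
\]
As a functional of $\xi'_\ell$, this factors through a fibre of the sheaf in the proof of Lemma \ref{L:Jacquet}. So it vanishes unless $x$ is anisotropic. For the same reason, for $N\in\Q^\times$ the function
\[
E_{N,h}(g)=E_{x_N}(t_N\,gh\,t_N^{-1})\qquad(g\in[G])
\]
is cuspidal, and hence rapidly decreasing. Parseval's formula on $[V]$ and Witt's theorem give
\begin{equation}\label{E:Parseval}
\int_{[Q]}|E(\xi')|^2=\sum_{N\in\Q^\times}\int_{G(\A)\bs H(\A)}\sum_\varphi\Big|\int_{[G]}\varphi(g)\,E_{N,h}(g)\,dg\Big|^2dh,
\end{equation}
where $\varphi$ runs over an orthonormal basis of cusp forms on $G$.

We compute the inner integral by Soudry's unfolding. Use \eqref{E:Siegel} with ${\rm Re}\,s\gg0$ and the families of Lemma \ref{L:Kirillov} (3). By the support condition at $\ell$, only the open orbit $P_r(\Q)Q(\Q)$ contributes on $Q(\A)$. By the Kirillov condition at $\ell$, the form $\varphi_s$ is cuspidal along the mirabolic subgroup at these points, so it is the sum of its Whittaker expansion. The orbit description in the proof of Lemma \ref{L:Kirillov} then shows that $E_{N,h}(g)$ becomes
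\[
\zeta^S(1+2s)^{r(r-1)/2}\sum_{\gamma\in U(\Q)\bs G(\Q)}\prod_vB_{\xi'_{s,v}}(\gamma g_vh_v,N).
\]
Its integral against $\varphi$ is therefore
\begin{equation}\label{E:Euler}
\zeta^S(1+2s)^{r(r-1)/2}\int_{U(\A)\bs G(\A)}W_\varphi(g)\prod_vB_{\xi'_{s,v}}(g_vh_v,N)\,dg .
\end{equation}
This vanishes unless $\varphi$ is generic and $N$ is a positive integer prime to $S$. It factorizes by the uniqueness of Whittaker models.

At $p\notin S$, the local factor is an integral \eqref{E:Psi}, by \eqref{E:Bbeta}. Its parameters are $m=v_p(N)$ and $X=(p^{-s},\dots,p^{-s})$. It equals $\Xi\,L(X)D(X)$, and $\Xi=1$ for almost all $p$. The factors $D(X)$ cancel the zeta function in \eqref{E:Euler}, and the factors $L(X)$ multiply to $L^S(\frac12+s,\pi)^r$. The factors at $S$ do not depend on $s$. So we may set $s=0$.

Now sum over $\varphi$ in the $\pi$-isotypic space and integrate over $h$. By Lemma \ref{L:Kirillov} (2), the places in $S$ give the sum over $\varphi$ in \eqref{E:weight}, multiplied by
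\[
Y^{(n+1)(n-2)/2}\,\chi_\infty(N/Y)^2=Y^{-n-1}\,N^{n(n+1)/2}\,\phi(N/Y).
\]
The factor $N^{n(n+1)/2}$ supplies the powers of $q$ in \eqref{E:Hm}. By \eqref{E:Ha} and \eqref{E:kappa}, the places outside $S$ then give
\[
N_\pi^{n(3-n)/2}\,\vol(K(N_\pi))\,\kappa_\pi(N/N_\pi)\,|L^S(\tfrac12,\pi)|^{2r}
\]
if $N_\pi\mid N$, and zero otherwise. The result does not depend on $u$, and the lemma follows from \eqref{E:Parseval}.
\end{proof}

\subsection{The moment for newforms}
We prove Theorem \ref{T:new}. Let $\cS(Y)$ be the sum in the theorem, and put $\mathcal Y=Y^{n+1}(\log Y)^A$. For a finite set $S'\supset S$, put
\[
\cS_{S'}(Y)=\sum_\pi\omega(\pi)\,|L^S(\tfrac12,\pi)|^{2r}\sum_{\substack{d\le Y/N_\pi\\ d\text{ prime to }S'}}\kappa_\pi(d).
\]
Thus $\cS_S(Y)=\sum_{N\le Y}M(N)$. Since $M(N)\ge0$, Theorem \ref{T:old} and a dyadic decomposition give
\begin{equation}\label{E:sharp}
\cS_S(Y)\sim\frac{C'}{n+1}\,\|\eta\|^2\,\mathcal Y .
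\end{equation}
We first show that each $\cS_{S'}(Y)/\mathcal Y$ converges, and then let $S'$ grow.

\subsubsection{Fixing the conductor at $S'\smallsetminus S$}
Fix exponents $a_p\ge0$ for $p\in S'\smallsetminus S$. Let $\eta'_p$ be supported on $UK_{a_p}$, with $\eta'_p(uk)=\psi_U^{-1}(u)$. Let $\omega'$ be the harmonic weight for $S'$ and $\eta\otimes\eta'$. It vanishes unless $a_{\pi_p}\le a_p$ for all these $p$. On the representations with $a_{\pi_p}=a_p$ for all these $p$, it is a fixed positive multiple of $\omega$.

Only finitely many families in the sense of \S\ref{SS:families} have conductor at most $a_p$, because each of them has vectors fixed by one of finitely many open subgroups. A generic representation is determined by its cuspidal support. So the $\theta$-tempered members of distinct families form disjoint compact subsets of the Bernstein variety.

Let $\Omega$ be the closure, in the Bernstein variety of $\prod_{p\in S'\smallsetminus S}G(\Q_p)$, of the set of local components that occur with $\omega'\ne0$. It is compact, and
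\[
g=\prod_{p\in S'\smallsetminus S}\mathbf 1_{a_{\pi_p}=a_p}\,|L(\tfrac12,\pi_p)|^{2r}
\]
is a continuous function on it. Form the sum \eqref{E:sharp} for $S'$ and $\eta\otimes\eta'$, and divide it by $\|\eta\|^2\mathcal Y$. Its terms define a positive measure $\mu_Y$ on $\Omega$, of bounded mass.

Let $z=\bigotimes z_p$ lie in the Bernstein center. Replacing $\eta'$ by $z\eta'$ multiplies $\omega'(\pi)$ by $|z(\pi^\vee)|^2$. So, by \eqref{E:sharp}, the integral of this function against $\mu_Y$ converges to a limit independent of $\eta$. Since $\Omega$ is the closure of a set of unitary representations, the Stone--Weierstrass theorem shows that these functions span a dense subspace of $C(\Omega)$. Hence $\mu_Y(g)$ converges.

After rescaling $Y$ by $\prod p^{a_p}$, this says that the part of $\cS_{S'}(Y)/(\|\eta\|^2\mathcal Y)$ with conductor exponents $a_p$ has a limit, which is independent of $\eta$.

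\subsubsection{Large conductor exponents}
Let $p\in S'\smallsetminus S$ and $k\ge0$. The set $\{x\in\Lambda_0:\langle x\rangle\in p^k\Z_p\}$ is open and compact. Convolve $\xi_p$ over $u(V)$ with the Fourier transform of its characteristic function. By Lemma \ref{L:Kirillov} (2), this multiplies $B_{\xi_p}(h,N)$ by the characteristic function of $p^k\mid N$. By Lemma \ref{L:Kirillov} (1), the norm of the new vector tends to $0$ as $k\to\infty$. Proposition \ref{P:key} and the proof of Lemma \ref{L:spectral} therefore give
\[
\lim_{k\to\infty}\ \limsup_{Y\to\infty}\ \mathcal Y^{-1}\sum_{N\le Y,\ p^k\mid N}M(N)=0 .
\]
This sum dominates the part of $\cS_{S'}(Y)$ with $a_{\pi_p}\ge k$. So we may sum the limits of the previous step over all $(a_p)$. We conclude that
\[
\cS_{S'}(Y)=(C_{S'}+o(1))\,\|\eta\|^2\,\mathcal Y
\]
for a constant $C_{S'}$ independent of $\eta$.

\subsubsection{Removing the oldforms}
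By \eqref{E:kappabound},
\begin{equation}\label{E:sandwich}
0\le\cS_{S'}(Y)-\cS(Y)\ll\sum_{\substack{d>1\\ d\text{ prime to }S'}}d^{1/2}\,\cS(Y/d),
\end{equation}
with an implied constant depending only on $n$. By \eqref{E:sharp}, we have $\cS(Y/d)\le\cS_S(Y/d)\ll d^{-n-1}\mathcal Y$ for $Y\ge2$. Since $\sum d^{-n-1/2}$ converges, the right side of \eqref{E:sandwich} is an arbitrarily small multiple of $\mathcal Y$ once $S'$ is large.

Hence $\cS(Y)/(\|\eta\|^2\mathcal Y)$ converges to $C=\lim_{S'}C_{S'}$. If $C$ were zero, then \eqref{E:sandwich} with $S'=S$ and dominated convergence would give $\cS_S(Y)=o(\mathcal Y)$. This contradicts \eqref{E:sharp}. So $C>0$, and Theorem \ref{T:new} is proved.\qed

\end{document}
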